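# Pin's problem on order-preserving transformations is undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1987 J.-É. Pin asked for an algorithm that decides whether a finite semigroup belongs to the pseudovariety **O** generated by the semigroups of order-preserving transformations of finite chains. We prove that no such algorithm exists, even for monoids with three generators. The proof reduces Hilbert's tenth problem to membership in **O**. It adapts an obstruction from the theory of co-lexicographically sorted automata: two equally labelled cycles whose runs are forced to interleave.

## 1. Introduction

Let $\mathcal O_n$ be the monoid of all order-preserving total maps of the chain $1<\dots<n$. A semigroup *divides* another if it is a homomorphic image of a subsemigroup of it. Since $\mathcal O_m\times\mathcal O_n$ embeds in $\mathcal O_{m+n}$, the divisors of the monoids $\mathcal O_n$ form a pseudovariety, that is, a class closed under division and finite products. It is denoted by $\mathbf O$. At the Szeged International Semigroup Colloquium in 1987, Pin asked for an algorithm deciding membership in $\mathbf O$ (see [4]).

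### Previous results

- Higgins [7] proved that $\mathbf O$ is self-dual and contains all finite bands, but not all finite $\mathcal R$-trivial semigroups.
- Vernitskii and Volkov [12] proved that $\mathbf O$ contains every finite semigroup whose idempotents form an ideal.
- Fernandes [5] proved that $\mathbf O$ contains the semigroups of injective order-preserving partial maps. Fernandes and Volkov [6] proved that it contains every semidirect product of a finite chain semilattice by a member of $\mathbf O$.
- Repnitskiĭ and Volkov [9] proved that $\mathbf O$ has no finite basis of pseudoidentities. Almeida and Volkov [2] found continuum many pseudovarieties between $\mathbf O$ and the aperiodic semigroups.
- Szykuła [11] proved that it is NP-complete to decide whether the states of a *given* automaton have a linear order preserved by all letters. In Pin's problem, by contrast, the size of the chain is unbounded.

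Pseudovarieties with undecidable membership are known to exist [1]. To my knowledge, the question for $\mathbf O$ has remained open.

### New results

Let $\mathbf{OD}\supseteq\mathbf O$ be the pseudovariety generated by the monoids of all order-preserving or order-reversing maps of finite chains. An *equation system* is a finite set of equations of the forms $X+Y=Z$ and $XY=Z$. It is *solvable* if it has a solution in positive integers.

**Theorem 1.** From an equation system $E$ one can compute a finite monoid $M_E$, generated as a monoid by three elements, such that:

1. if $E$ is solvable, then $M_E\in\mathbf O$;
2. if $E$ is not solvable, then $M_E\notin\mathbf{OD}$.

**Corollary 2.**

1. Membership is undecidable for every class between $\mathbf O$ and $\mathbf{OD}$. For $\mathbf O$ it is complete for the recursively enumerable sets.
2. No computable function $F$ has the property that every $S\in\mathbf O$ divides $\mathcal O_{F(|S|)}$.
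3. It is undecidable whether a regular language over three letters is a Boolean combination of ordered languages. Here a language is *ordered* [10] if it is accepted by a complete DFA whose transitions preserve a linear order on the states.

Apart from basic facts on syntactic monoids, we use only the Davis–Putnam–Robinson–Matiyasevich theorem [8]: solvability of polynomial equations in positive integers is complete for the recursively enumerable sets. The same then holds for equation systems. Indeed, write an equation with positive coefficients on both sides and introduce a variable for each intermediate sum and product. The equation $UU=U$ defines the constant $1$, and $UX=Y$ then expresses equality.

### Method

Becker et al. [3, §3] show that a regular language has deterministic co-lexicographic width at least $p$ exactly when its minimum DFA has $p$ distinct states that lie on cycles with a common label and have pairwise overlapping intervals. Pumping the label produces interleaved monotone sequences, which no finite totally sorted automaton can keep apart. Their lower bound [3, §5] plants such cycles and uses a gadget to force the overlap.

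We use this idea when the order is unknown. The useful feature is that a finite chain can keep two interleaved runs apart for any *bounded* number of turns, but not for all numbers of turns. We plant pairs of equally labelled cycles and force every separating chain to satisfy one of two conditions: some pair interleaves, or the chain obeys inequalities that encode $E$. The first option handles all words in which some cycle is traversed few times. The remaining words can be handled exactly when $E$ is solvable. This lets us construct the language without knowing the size of a solution.

Section 3 encodes arithmetic in order-preserving maps. Section 4 adds the interleaving option. Section 5 turns the resulting constraints into one regular language.

## 2. Preliminaries

We write $\mathbb N=\{0,1,\dots\}$, and $\lambda$ for the empty word. A word is *simple* if it is nonempty and has no repeated letter.

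An *action* of an alphabet on a nonempty chain $Q$ assigns an order-preserving map $Q\to Q$ to each letter. Words act on the right. We use two facts throughout.

- **(F1)** If $pw<p'w$, then $p<p'$.
- **(F2)** The sequence $p,pw,pw^2,\dots$ is monotone. Hence $pw^N=pw^{N+1}$ if $Q$ is finite and $N\ge|Q|$.

To *pad* an action is to add new least and greatest points, fixed by all letters.

To *thicken* an action is to replace $Q$ by $Q\times\{-1,0,1\}$, ordered lexicographically, with $(p,j)a=(pa,0)$. We write $p^\flat,p,p^\sharp$ for the three copies of $p$. For every word $w$, including $\lambda$,

$$pw>q\ \Rightarrow\ p^\flat w>q^\sharp,\qquad pw<q\ \Rightarrow\ p^\sharp w<q^\flat. \tag{1}$$

A language $L$ is an **O-language** if there are finitely many actions on finite chains such that any $u\in L$ and $v\notin L$ induce different maps in at least one of them. Placing the chains one above another shows that one action suffices. Thus the syntactic monoid of an O-language is a quotient of a submonoid of some $\mathcal O_n$, and lies in $\mathbf O$.

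O-languages are closed under Boolean operations and include the ordered languages. Each is a Boolean combination of ordered languages of the form $\{w:pw=q\}$. So the O-languages are exactly the Boolean combinations of ordered languages.

A *signature* consists of a finite set of constants and a finite alphabet $\Gamma$. A *term* is an expression $cw$, with $c$ a constant and $w\in\Gamma^*$. An *atom* is a strict inequality between two terms. A *structure* is an action of $\Gamma$ on a chain, together with a point of the chain for each constant.

## 3. Arithmetic with order-preserving maps

A **drift system** consists of a signature with two distinguished constants $r,R$, a finite set $\Phi$ of atoms containing $r<R$, and two finite sets $U,D$ of simple words. A *solution* is a structure, possibly infinite, that satisfies $\Phi$ and, for all sufficiently large $N$,

$$rw^N>R\quad(w\in U),\qquad Rw^N<r\quad(w\in D). \tag{2}$$

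By (F2), it is enough to find one such $N$ for each word. In any solution,

$$pw>p\quad(w\in U),\qquad pw<p\quad(w\in D)\qquad\text{for all }p\in[r,R]. \tag{3}$$

For example, $pw\le p$ would give $rw^N\le pw^N\le p\le R$ for all $N$.

**Proposition 3.** From an equation system $E$ one can compute a drift system that has a solution if and only if $E$ is solvable.

### Construction

To *impose* $\alpha\prec\beta$, for simple words $\alpha,\beta$, means to take a fresh letter $\gamma$, put $\alpha\gamma$ in $D$, and put $\beta\gamma$ in $U$. By (3) and (F1), every solution then satisfies $p\alpha<p\beta$ for all $p\in[r,R]$.

The constants are $r,R$ and the variables of $E$. There are letters $f,\sigma$, and four letters $g_X,h_X,\bar g_X,\bar h_X$ for each variable $X$. Put $f$ in $U$. Include the atom $r<R$ and, for every $X$, the atoms $rf<X$ and $Xf<R$. Add the following for every $X$.

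| Row | Atom | Imposed comparison |
|---|---|---|
| (a) | $r<r\sigma$ | $\sigma f\prec f\sigma$ |
| (b) | $X\sigma<rg_X$ | $g_Xf\prec fg_X$ |
| (c) | $r<rh_X$ | $h_Xg_X\prec fh_X$ |
| (d) | $rf\bar g_X<X$ | $f\bar g_X\prec\bar g_Xf$ |
| (e) | $rf\bar h_X<rf$ | $f\bar h_X\prec\bar h_X\bar g_X$ |

Finally, include two atoms for each equation:

$$\begin{aligned}
X+Y=Z:&\qquad Y\sigma g_X<Z,\quad Z\sigma<Y\bar g_X;\\
XY=Z:&\qquad Y\sigma h_X<Z,\quad Z\sigma<Y\bar h_X.
\end{aligned} \tag{4}$$

### A solution of the drift system solves $E$

Put $p_j=rf^j$. This sequence is nondecreasing and eventually exceeds $R$. For each variable we have $Xf<R<Rf$, so $X<R$. Let $x$ be the largest index with $p_x\le X$. Then

$$x\ge1,\qquad p_x\le X<p_{x+1}\le Xf<R.$$

Define $y,z,\dots$ in the same way from the other variables. Let $K$ be the maximum of $x+1$ over all variables. The imposed comparisons hold at $p_0,\dots,p_K$, since these points lie in $[r,R]$.

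Omitting the subscript $X$, we claim:

- (a) $p_j\sigma\ge p_j$ for $j\le K$;
- (b) $p_jg\ge p_{j+x}$ for $j\le K$;
- (c) $p_jh\ge p_{\min(jx,K)}$ for $j\le K$;
- (d) $p_{j+1}\bar g\le p_{j+x+1}$ for $j<K$;
- (e) $p_{j+1}\bar h\le p_{jx+1}$ whenever $jx<K$.

We prove these in order, each by induction on $j$. The case $j=0$ follows from the atom in the corresponding row. For (b) we also use $X\sigma\ge p_x\sigma\ge p_x$. With $i=\min(jx,K)$, the induction steps are

$$\begin{aligned}
p_{j+1}\sigma&>p_j\sigma f\ge p_{j+1},\\
p_{j+1}g&>p_jgf\ge p_{j+x+1},\\
p_{j+1}h&>p_jhg\ge p_ig\ge p_{i+x}\ge p_{\min((j+1)x,K)},\\
p_{j+2}\bar g&<p_{j+1}\bar gf\le p_{j+x+2},\\
p_{j+2}\bar h&<p_{j+1}\bar h\bar g\le p_{jx+1}\bar g\le p_{(j+1)x+1}.
\end{aligned}$$

For an equation $X+Y=Z$, the atoms (4) give

$$p_{x+y}\le Y\sigma g_X<Z<p_{z+1},\qquad p_z\le Z\sigma<Y\bar g_X\le p_{x+y+1}.$$

Hence $x+y=z$.

For an equation $XY=Z$, we first get $p_{\min(xy,K)}\le Y\sigma h_X<Z<p_{z+1}$. As $z<K$, this gives $xy\le z<K$. Now (e) applies and gives $p_z\le Z\sigma<Y\bar h_X\le p_{xy+1}$. Hence $xy=z$.

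### A solution of $E$ solves the drift system

Let $x,y,\dots$ be the positive integer values of the variables. We use the chain $\mathbb R$ and parameters $\varepsilon,\eta,\delta\in(0,1)$. Put $r=0$, let $R$ be the largest value plus $2$, and put $X=x+1-\delta$.

Let $f(t)=t+1$. Define $\sigma$ on $[0,1]$ by linear interpolation through

$$(0,\delta),\qquad(1-\delta,2\delta),\qquad(1,1+2\delta),$$

and extend it to $\mathbb R$ by $\sigma(t+1)=\sigma(t)+1+\delta$. Then $\sigma(X)=x+(x+2)\delta$. Put

$$\begin{aligned}
g_X(t)&=(1+\eta)t+x+\eta,& h_X(t)&=(x+\varepsilon)t+\varepsilon,\\
\bar g_X(t)&=(1-\eta)t+x,& \bar h_X(t)&=(x-\varepsilon)(t-1)+1-\varepsilon.
\end{aligned}$$

All these maps are increasing homeomorphisms of $\mathbb R$.

As the three parameters tend to $0$, the two sides of each atom in (4) tend to $z$ and $z+1$. Fix $\varepsilon$ so small that (4) holds whenever $\eta,\delta\le\varepsilon$. Next choose $\eta\le\varepsilon$ such that, for all $X$ and all $t\in[0,R]$,

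$$\eta\,(h_X(t)+1)<\varepsilon,\qquad \eta\,\bar h_X(t)<\varepsilon.$$

These two conditions are exactly the pointwise comparisons in rows (c) and (e). The comparisons in rows (a), (b), (d) hold with gaps $\delta,\eta,\eta$. Finally choose $\delta$ with $(x+2)\delta<\eta$ for all $X$. Substitution shows that all remaining atoms hold.

It remains to interpret the fresh letter $\gamma$ of each comparison $\alpha\prec\beta$. Let it be the inverse of the increasing homeomorphism $t\mapsto(t\alpha+t\beta)/2$. Then $t\alpha\gamma<t<t\beta\gamma$ on $[0,R]$. The orbit of $0$ under $\beta\gamma$ must exceed $R$, since otherwise it would converge to a fixed point in $[0,R]$. Likewise, the orbit of $R$ under $\alpha\gamma$ falls below $0$. So (2) holds, and Proposition 3 is proved. ∎

## 4. Interleaved cycles

A **covering system** consists of:

- a signature;
- a formula $\Psi$ built from atoms using $\wedge$ and $\vee$;
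- simple words $w_1,\dots,w_m$, with four distinguished constants $a_i,b_i,a_i',b_i'$ for each $i$.

A *model* is a **finite** structure satisfying $\Psi$. It *serves* a pair $(k,\ell)\in\mathbb N^m\times\mathbb N^m$ if

$$a_iw_i^{\ell_i}>b_i\quad\text{and}\quad a_i'w_i^{k_i}<b_i'\qquad\text{for all }i. \tag{5}$$

The system is *coverable* if there is a finite set of models such that every pair is served by one of them.

**Proposition 4.** From a drift system one can compute a covering system, with $\Psi$ a conjunction of atoms, that is coverable if and only if the drift system has a solution.

**Proof.** List the words of $U$ and then those of $D$ as $w_1,\dots,w_m$. Call each index *up* or *down* accordingly. Add $4m$ new constants $a_i,b_i,a_i',b_i'$, and define

$$\begin{aligned}
\mathrm{Drift}&=\Phi\wedge\bigwedge_{i\text{ up}}(a_i<r\wedge R<b_i)\wedge\bigwedge_{i\text{ down}}(R<a_i'\wedge b_i'<r),\\
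\mathrm{Overlap}_i&=(b_i'<b_i)\wedge(a_i<a_i'\ \vee\ a_i<a_i'w_i),\\
\Psi&=\mathrm{Drift}\vee\mathrm{Overlap}_1\vee\dots\vee\mathrm{Overlap}_m.
\end{aligned}$$

We remove the disjunctions at the end of the proof.

*A cover gives a solution.* Let $N$ bound the sizes of the models in a finite cover. Take a model serving the pair all of whose entries equal $N$. If it satisfied $\mathrm{Overlap}_i$, then (F2) would give $a_iw_i^N\le a_i'w_i^N$ under either disjunct. This would yield

$$b_i<a_iw_i^N\le a_i'w_i^N<b_i'<b_i,$$

which is impossible. So the model satisfies $\mathrm{Drift}$. For up indices, $rw_i^N\ge a_iw_i^N>b_i>R$. For down indices, $Rw_i^N\le a_i'w_i^N<b_i'<r$. The model is therefore a solution.

*A solution gives a cover.* First observe that any inequality in (5) whose two constants are still unassigned can be made true for all exponents. Pad the structure and put the two constants at the appropriate new endpoints. We call this *discharging* the inequality.

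Take a solution and an $N$ for which (2) holds. Let $Q_0$ be the finite set of values of all constants and of all prefixes of the terms in $\Phi$ and (2). Redefine each letter on $Q_0$ by rounding its old value down to a point of $Q_0$, using $\min Q_0$ if there is no such point. The new maps preserve order, and the listed terms keep their values. By (F2), the inequalities (2) now hold in $Q_0$ for all exponents at least $N$.

Thicken this structure. Put $a_i=r^\flat$ and $b_i=R^\sharp$ for up indices. Put $a_i'=R^\sharp$ and $b_i'=r^\flat$ for down indices. Discharge the other inequalities. The result satisfies $\mathrm{Drift}$. By (1), it serves every pair whose entries are all at least $N$.

For each $i$ and each $0\le s<N$ we build two more models, starting from the chain $\{0,\dots,4s+4\}$. The first letter of $w_i$ acts as a shift, truncated at the ends of the chain. All other letters act as the identity. Since $w_i$ is simple, it acts as the same shift.

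| Shift | $a_i$ | $a_i'$ | $b_i$ | $b_i'$ | (5) holds at $i$ whenever |
|---|---|---|---|---|---|
| $+4$ | $3$ | $0$ | $4s+2$ | $4s+1$ | $k_i\le s\le\ell_i$ |
| $-4$ | $4s+3$ | $4s+4$ | $2$ | $1$ | $\ell_i\le s<k_i$ |

Both structures satisfy $\mathrm{Overlap}_i$. Discharge the inequalities at all other indices, and assign the remaining constants arbitrarily. Every pair with $s=\min(k_i,\ell_i)<N$ is served by one of these two models. Thus $2mN+1$ models serve all pairs.

*Removing disjunctions.* Write $\Psi$ in conjunctive normal form. For each clause $\bigvee_{j=1}^h(t_j<t_j')$, take fresh letters $z_1,\dots,z_h$ and replace the clause by the atoms

$$t_jz_j<t_{j+1}'z_{j+1}\qquad(1\le j\le h,\text{ indices modulo }h).$$

These atoms imply the clause: if $t_j'\le t_j$ for all $j$, they give a cycle of strict inequalities.

Conversely, suppose that the clause holds in a finite structure. By cyclic symmetry, assume $t_1<t_1'$. Pad until there are points $q_1<\dots<q_{h+1}$. For $j\ge2$, let $z_j$ be constant with value $q_j$. Let $z_1$ send the points $\le t_1$ to $q_1$, and all other points to $q_{h+1}$. The new atoms then hold.

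Neither direction changes the pairs that a model serves, so coverability is preserved. ∎

## 5. From constraints to one regular language

**Proposition 5.** From a covering system whose formula is a conjunction of atoms, one can compute a regular language $L$ that is an O-language if and only if the system is coverable.

### 5.1 Construction

Introduce a new *middle constant* for each atom of $\Psi$. List all constants, original and middle, as $c_1,\dots,c_n$. Put $T=n+m$, and

$$W_i=\{\lambda\}\quad(1\le i\le n),\qquad W_{n+\nu}=w_\nu^*\quad(1\le\nu\le m).$$

We define two sets $J^+,J^-$ of *jumps*. A jump is a triple $(i,y,j)$ with $1\le i,j\le T$ and $y\in\Gamma^*$.

- For each atom $c_iy<c_{i'}y'$ with middle constant $c_j$, put $(i,y,j)$ in $J^+$ and $(i',y',j)$ in $J^-$.
- For each $\nu$, if $a_\nu$ is $c_i$ and $b_\nu$ is $c_j$, put $(n+\nu,\lambda,i)$ and $(j,\lambda,n+\nu)$ in $J^+$.
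- For each $\nu$, if $a_\nu'$ is $c_i$ and $b_\nu'$ is $c_j$, put $(n+\nu,\lambda,i)$ and $(j,\lambda,n+\nu)$ in $J^-$.

Every jump has $i\ne j$. Within each of the two sets, a jump is determined by $(i,j)$.

Take new letters $d_0^\pm,\dots,d_T^\pm$, called *markers*. For $j<n$ we identify $d_j^+=d_j^-=d_j$. All other markers are distinct. The markers $d_T^+$ and $d_T^-$ are *terminal*. Let $A$ consist of $\Gamma$ and the markers.

For each sign, define a graph $G^\pm$ on the vertices $d_0^\pm,\dots,d_T^\pm$, with edges labelled by languages:

- a *spine edge* $d_{i-1}^\pm\to d_i^\pm$ with label $W_i$, for $1\le i\le T$;
- a *jump edge* $d_{i-1}^\pm\to d_j^\pm$ with label $\{y\}$, for each $(i,y,j)\in J^\pm$.

There are no parallel edges. No edge enters $d_0$, and no edge leaves a terminal marker.

A *block* of sign $\pm$ is obtained from a walk in $G^\pm$ from $d_0$ to $d_T^\pm$. We write down its vertices and insert, between consecutive vertices, a word from the label of the edge. A block determines its sign and its walk.

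Let $P$ be the set of blocks, of either sign, that use at least one jump edge. The other blocks follow a spine. We write them as $F_\ell^+$ and $F_k^-$, where $\ell,k\in\mathbb N^m$ give the exponents of $w_1,\dots,w_m$. Let $B$ be the set of all blocks, and define

$$L=P^*\,\{F_\ell^+:\ell\in\mathbb N^m\}\,B^*.$$

This language is effectively regular. Each block contains $d_0$ only as its first letter, so factorization into blocks is unique. Thus a word of $B^*$ lies in $L$ exactly when it has a jump-free block and the first such block is positive.

### 5.2 Recognizing the format

**Lemma 6.** $B^*$ is an O-language.

**Proof.** Call a language a *threshold language* if it is accepted by an action on a finite chain, with an initial point and an upward closed set of accepting points. Threshold languages are O-languages. They are closed under complement, by reversing the chain. Besides the empty language, they include:

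- the words of length greater than $s$, using a truncated counter;
- the words containing a fixed word $y$ as a subsequence, counting the letters of $y$ matched greedily;
- the words beginning with a letter from a given set, using three points, with the initial point in the middle and the two ends fixed;
- the words ending with a letter from a given set, using two points and constant maps;
- the words containing a given two-letter factor $ab$.

For the last item use the chain $0<1<2$, with $0$ initial and $2$ accepting and fixed. The letter $b$ sends $1$ to $2$. In all other cases, a letter sends a point of $\{0,1\}$ to $1$ if the letter is $a$, and to $0$ otherwise.

Consequently the complement in $\Gamma^*$ of every edge label, and of $\emptyset$, is a finite union of threshold languages. Indeed, a word differs from $y$ exactly when it is longer than $y$ or does not contain $y$ as a subsequence. For simple $w$, a word lies outside $w^*$ exactly when it has a wrong first letter, a wrong last letter, or a two-letter factor that does not occur in $ww$.

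Let $L_0$ consist of $\lambda$ and the words satisfying the following conditions:

- the first letter is $d_0$ and the last letter is terminal;
- in every two-letter factor, the first letter is terminal if and only if the second is $d_0$.

By the list above, $L_0$ is an O-language. Its words split into *segments*, each running from a $d_0$ to the next terminal marker. That marker gives the segment a sign.

A word of $L_0$ lies outside $B^*$ exactly when some segment, of sign $\tau$ say, has a factor $dyd'$ where $d,d'$ are markers and $y\in\Gamma^*$ is not in the label of $d\to d'$ in $G^\tau$. Here a missing edge has label $\emptyset$.

It therefore suffices to fix a sign $\tau$, a nonterminal marker $d$, a marker $d'$ and a threshold language $H\subseteq\Gamma^*$, and to detect whether some segment of sign $\tau$ has a factor in $dHd'$. Let $Q_H$ be the chain accepting $H$. Use the chain

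$$\mathsf{idle}<Q_H<\mathsf{flag}<\mathsf{alarm}.$$

Letters of $\Gamma$ act on $Q_H$ as given and fix the other points. A marker acts by composing two maps.

1. Fix $\mathsf{flag}$ and $\mathsf{alarm}$. If the marker is $d'$, send the accepting points of $Q_H$ to $\mathsf{flag}$. Send all remaining points to the initial point of $Q_H$ if the marker is $d$, and to $\mathsf{idle}$ otherwise.
2. If the marker is not terminal, do nothing. Otherwise fix $\mathsf{alarm}$, send $\mathsf{flag}$ to $\mathsf{alarm}$ if the marker is $d_T^\tau$, and send all remaining points to $\mathsf{idle}$.

Both maps preserve order. A word of $L_0$ sends $\mathsf{idle}$ to $\mathsf{alarm}$ exactly when it has a segment of the required kind. ∎

### 5.3 If the system is coverable, then $L$ is an O-language

We build one action of $A$ from each model in a finite cover. Thicken the model to obtain a chain $Q$, and pad twice to obtain

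$$-\infty<\bot<Q<\top<+\infty.$$

Call the points of $[\bot,\top]$ *inner*. For $1\le i\le T$, define points $s_i^\pm,t_i^\pm\in Q$ as follows.

- If $c_i$ is an original constant, all four points equal its value.
- If $c_i$ is the middle constant of an atom whose left side has value $p$, all four equal $p^\sharp$.
- For $i=n+\nu$, put $s_i^+=a_\nu^\flat$, $t_i^+=b_\nu^\sharp$, $s_i^-=(a_\nu')^\sharp$ and $t_i^-=(b_\nu')^\flat$.

We omit the sign when $i\le n$. Since the model satisfies every atom, the definition of the jumps gives

$$s_i^+y<t_j^+\ \text{ for }(i,y,j)\in J^+,\qquad s_i^-y>t_j^-\ \text{ for }(i,y,j)\in J^-. \tag{6}$$

Put $s_{T+1}^+=+\infty$ and $s_{T+1}^-=-\infty$. All markers fix $\pm\infty$. On an inner point $p$, let $pd_0=s_1$, and for $1\le j<n$ let

$$pd_j=\begin{cases}\bot&p<t_j,\\ s_{j+1}&p=t_j,\\ \top&p>t_j.\end{cases}$$

For $n\le j\le T$, let

$$pd_j^+=\begin{cases}\bot&p<t_j^+,\\ s_{j+1}^+&p\ge t_j^+,\end{cases}
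\qquad
pd_j^-=\begin{cases}s_{j+1}^-&p\le t_j^-,\\ \top&p>t_j^-.\end{cases}$$

All these maps preserve order.

*Every block of $P$ sends inner points to inner points.* Consider a positive block of $P$, read from an inner point. As long as it follows the spine, the current point just after $d_{i-1}^+$ is either $s_i^+$ or $\bot$, by induction on $i\le T$. At the first jump $(i,y,j)$, reading $y$ gives an inner point below $t_j^+$, by (6). The next marker sends this point to $\bot$, which all remaining letters of the block fix. Symmetrically, a negative block of $P$ sends every inner point to $\top$.

*If the model serves $(k,\ell)$, then $F_\ell^+$ sends every inner point to $+\infty$, and $F_k^-$ sends every inner point to $-\infty$.* We have $s_i=t_i$ for $i\le n$. By (1) and (5), we also have $s_{n+\nu}^+w_\nu^{\ell_\nu}>t_{n+\nu}^+$. So the run of $F_\ell^+$ passes through $s_1^+,\dots,s_{T+1}^+$. The negative case is symmetric.

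Now take $u\in L$ and $v\notin L$. If $v\notin B^*$, Lemma 6 distinguishes them. Otherwise, let $F_\ell^+$ be the first jump-free block of $u$. Either the first jump-free block of $v$ is some $F_k^-$, or $v\in P^*$, in which case we choose $k$ arbitrarily. In the action built from a model serving $(k,\ell)$, we have $\bot u=+\infty\ne\bot v$.

Only finitely many actions were used, so $L$ is an O-language.

### 5.4 If $L$ is an O-language, then the system is coverable

**Lemma 7.** Fix an action on a finite chain, a set $P$ of words, and two words $u,v$. Put $C=P\cup\{u,v\}$. Suppose that no word of $P^*uC^*$ induces the same map as a word of $P^*vC^*$. Then there is a point $q$ such that, after possibly reversing the chain,

$$qv<q\pi<qu\qquad\text{for all }\pi\in P.$$

**Proof.** We use a standard minimal-rank argument. Every monoid $S$ of order-preserving maps of a finite chain has an element $e$ with $ese=e$ for all $s\in S$. To see this, choose $e$ with an image $I$ of least size. The image $Ise$ of $ese$ is contained in $I$, so it equals $I$. Thus $se$ permutes $I$. As it preserves order, it fixes $I$ pointwise.

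Choose a word $e\in P^*$ that induces such an element of the monoid induced by $P^*$. Put $\alpha=ue$ and $\beta=ve$. Choose $z\in\{\alpha,\beta\}^*$ that induces such an element of the monoid induced by $\{\alpha,\beta\}^*$.

By hypothesis, $e\alpha z$ and $e\beta z$ induce different maps. So some point $q$ in the image of $e$ has $q\alpha z\ne q\beta z$.

Suppose that $q\alpha\ge q$ and $q\beta\ge q$. Then both maps preserve the set $\{p:p\ge q\}$, so $q\le q\alpha z$. Therefore

$$q\beta z\le q\alpha z\beta z=q\alpha z.$$

Exchanging $\alpha$ and $\beta$ gives the opposite inequality, a contradiction. In the same way, $q\alpha$ and $q\beta$ cannot both be at most $q$.

So, after possibly reversing the chain, $qve<q<que$. Since $q$ lies in the image of $e$, we have $q=q\pi e$ for every $\pi\in P$. Cancelling $e$ by (F1) finishes the proof. ∎

Fix an action on a finite chain $Q$ that distinguishes the words of $L$ from all other words. Fix a pair $(k,\ell)$. Lemma 7 applies with $u=F_\ell^+$ and $v=F_k^-$. It gives a point $q$ and an orientation of $Q$ such that

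$$qF_k^-<q\pi<qF_\ell^+\qquad(\pi\in P). \tag{7}$$

In the run of $F_\ell^+$ from $q$, let $s_i^+$ be the point just after $d_{i-1}^+$, and let $t_i^+$ be the point just before $d_i^+$. Define $s_i^-,t_i^-$ in the same way from $F_k^-$. For $i\le n$, all four points equal $qd_0\cdots d_{i-1}$. Interpret $c_i$ as this point.

Let $(i,y,j)\in J^+$. Form a word $\pi$ by concatenating the prefix of $F_\ell^+$ ending with $d_{i-1}^+$, the word $y$, and the suffix of $F_\ell^+$ beginning with $d_j^+$. Then $\pi\in P$. Cancelling this suffix in $q\pi<qF_\ell^+$ gives $s_i^+y<t_j^+$. The same argument with the first inequality of (7) gives $s_i^-y>t_j^-$ for $(i,y,j)\in J^-$. So these points satisfy (6).

For an atom $c_iy<c_{i'}y'$ with middle constant $c_j$, we obtain $c_iy<c_j<c_{i'}y'$. Hence the structure is a model. The remaining jumps give

$$\begin{aligned}
a_\nu w_\nu^{\ell_\nu}&\ge s_{n+\nu}^+w_\nu^{\ell_\nu}=t_{n+\nu}^+>b_\nu,\\
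a_\nu'w_\nu^{k_\nu}&\le s_{n+\nu}^-w_\nu^{k_\nu}=t_{n+\nu}^-<b_\nu'.
\end{aligned}$$

So the model serves $(k,\ell)$.

The model depends only on $q$ and the orientation. Therefore at most $2|Q|$ models serve all pairs. This completes the proof of Proposition 5. ∎

## 6. Proofs of the main results

**Proof of Theorem 1.** By Propositions 3, 4 and 5, we can compute from $E$ a regular language $L$, over an alphabet $A=\{\alpha_1,\dots,\alpha_s\}$, that is an O-language if and only if $E$ is solvable.

Read words over $\{\mathsf{up},\mathsf{dn},\mathsf{do}\}$ with a counter that starts at $0$. The letters $\mathsf{up}$ and $\mathsf{dn}$ add and subtract one. The letter $\mathsf{do}$ outputs $\alpha_i$ if the counter equals $2i$ with $1\le i\le s$, and otherwise outputs nothing.

Let $L'$ be the set of words for which the counter stays in $[0,2s]$ and the output lies in $L$. This language is effectively regular. Let $M_E$ be its syntactic monoid.

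Suppose that $E$ is solvable, and let an action on a finite chain $Q$ witness that $L$ is an O-language. Order $\{0,\dots,2s\}\times Q$ lexicographically, and add fixed least and greatest points. Let $\mathsf{up}$ and $\mathsf{dn}$ change the first coordinate, sending overflow to the greatest point and underflow to the least. Let $\mathsf{do}$ act as $\alpha_i$ on layer $2i$, for $1\le i\le s$, and as the identity on the other layers. These maps preserve order.

The images of the points $(0,q)$ under a word determine whether its counter stays in range. If it does, they also determine the map induced by its output. Hence $L'$ is an O-language, and $M_E\in\mathbf O$.

Conversely, suppose that $M_E\in\mathbf{OD}$. Then $M_E$ is a quotient of a subsemigroup of a finite product of monoids of order-preserving or order-reversing maps. Choose a preimage in this subsemigroup for each of the three generators. Two nonempty words with the same value in the product then agree on membership in $L'$.

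Define a morphism by

$$\varphi(\alpha_i)=\mathsf{up}^{2i}\,\mathsf{do}\,\mathsf{dn}^{2i}\,\mathsf{do}.$$

Then $\varphi^{-1}(L')=L$. Every letter occurs an even number of times in $\varphi(\alpha_i)$, so this word preserves order in every factor of the product. We obtain finitely many actions of $A$ on finite chains that distinguish the nonempty words of $L$ from the nonempty words outside $L$. One more action, by constant maps on two points, distinguishes $\lambda$ from all other words. Thus $L$ is an O-language, and $E$ is solvable. ∎

**Proof of Corollary 2.** Theorem 1 reduces solvability of equation systems to membership in any class between $\mathbf O$ and $\mathbf{OD}$. For fixed $n$, exhaustive search decides whether a finite semigroup divides $\mathcal O_n$. So membership in $\mathbf O$ is recursively enumerable, which proves part 1. A computable bound on $n$ would make it decidable, which proves part 2. Finally, the proof of Theorem 1 shows that $L'$ is an O-language exactly when $E$ is solvable, which proves part 3. ∎
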